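\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\fpr}{\operatorname{fpr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}

\begin{document}

\title[A Guralnick--Thompson theorem for graphs]
{A Guralnick--Thompson theorem for graphs, and finiteness of primitive isospectral drums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Frohardt and Magaard proved that the composition factors of the monodromy group of a covering $X\to\PP^1$ are cyclic, alternating, or of order bounded in terms of the genus of $X$. We prove the analogous statement for every finite permutation group with a Schreier graph that is planar or, more generally, excludes a fixed minor. We also describe the large primitive groups with such a graph. It follows that there is an absolute bound for the number of tiles in a noncongruent transplantable pair of plane drums with primitive operator group, whatever the shape of the tile and the number of holes. This settles the primitive case of a question of Giraud and Thas.
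\end{abstract}

\maketitle

\section{Introduction}

Frohardt and Magaard, completing the proof of a conjecture of Guralnick and Thompson~\cite{gut}, show in~\cite{fm} that a composition factor of the monodromy group of a branched covering $X\to\PP^1$ is cyclic, alternating, or of order bounded in terms of the genus of $X$. The primitive monodromy groups of large degree in a given genus have since been classified, the last step being due to Neftin and Zieve~\cite{nz}.

Given a permutation group $G\subset\Sym(\Omega)$ and a set of generators $\Sigma$, the {\it Schreier graph} has vertex set $\Omega$, and joins $x$ to $sx$ for $s\in\Sigma$. A monodromy group has a Schreier graph drawn on $X$, namely the inverse image of a bouquet of loops. This drawing is special, because the generators leave every vertex in the same cyclic order. The theorems above rest on the Riemann--Hurwitz formula, and so on this cyclic order. They do not apply to a Schreier graph that is merely planar. For {\it automorphism} groups no drawing is needed: Grohe, Schweitzer and Wiebking~\cite{gsw}, proving a conjecture of Babai, show that the composition factors of the automorphism group of a graph with no $K_h$ minor are cyclic, alternating, or of order bounded in terms of $h$.

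Planar Schreier graphs with no prescribed cyclic order arise in Kac's problem of hearing the shape of a drum. The isospectral plane domains of~\cite{gww,bcds} are obtained by unfolding one polygonal tile in two different ways. Each side of the polygon defines an involution on the set of tiles, and these involutions generate the {\it operator group}. The two drums are {\it transplantable} if the two systems of involutions are conjugate by an invertible matrix, and they are then isospectral. The operator groups in these examples are $\mathrm{PSL}_3(2)$, $\mathrm{PSL}_3(3)$, $\mathrm{PSL}_4(2)$ and $\mathrm{PSL}_3(4)$, acting on $7$, $13$, $15$ and $21$ tiles. Giraud and Thas~\cite{git} ask which other simple groups can occur, and also:
\begin{quote}
``can one show that there are infinitely many pairs of involution graphs that yield isospectral pairs?''
\end{quote}
Herbrich~\cite{her} obtains infinitely many pairs by subdividing the tile of a given pair. Subdivision makes the operator group imprimitive, and the question remains for primitive groups; primitivity is one of the conditions by which Thas~\cite{thas} defines irreducible pairs. Okada and Shudo~\cite{os} enumerate pairs with at most $13$ tiles by computer. Schillewaert and Thas~\cite{st} prove there are no new pairs when the group is doubly transitive and the tiles are glued along a tree. The double of a drum is a branched covering of the sphere whose genus is the number of holes, so the genus theorems bear on drums with a bounded number of holes, but not on drums in general.

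\vspace{0.5cm}

We prove here that the genus can be replaced by an excluded minor. {\it If a finite permutation group has a Schreier graph with no $K_h$ minor, then its composition factors are cyclic, alternating, or of order bounded in terms of $h$} (Theorem~\ref{factors}). There is no restriction on the number of generators. The statement contains the theorem of Frohardt and Magaard, which we do not use. For primitive groups we show more: such a group has an abelian normal subgroup of bounded index, or it comes from an alternating group acting on subsets (Theorem~\ref{primitive}). In large degree the action is then determined by its character. Therefore {\it a noncongruent transplantable pair of plane drums with primitive operator group has a bounded number of tiles} (Theorem~\ref{drums}), and for primitive groups the answer to the question above is negative.

The proof compares two estimates for the number of fixed points. In section~\ref{two} we give upper bounds, in terms of a suitable rank of a group element. In section~\ref{three} we obtain from the separator theorem a lower bound, valid on average over any list of short words. It takes the place of the Riemann--Hurwitz formula. When all nontrivial elements have few fixed points, the two bounds force the group to have quadratic growth, and Gromov's theorem applies. The difficult groups are those, like $\mathrm{SL}_d(2)$, in which an element may fix half of the points. For these we show in section~\ref{four} that a short word of small rank would have too many independent conjugates.

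Our constants come from a compactness argument and are not explicit. In particular we do not decide whether the four groups above are the only primitive operator groups of noncongruent transplantable plane drums.

\vspace{.2in}
\noindent {\bf Notation and terminology.}
Groups and graphs are finite, and graphs have no loops or multiple edges. A minor of a graph is obtained from a subgraph by contracting edges, and $K_h$ is the complete graph on $h$ vertices. For $G\subset \Sym(\Omega)$ we write $n=\#\Omega$, and $\fpr(g)$ for the proportion of points of $\Omega$ fixed by $g$. A generating set $\Sigma$ is assumed to be symmetric and to contain $1$; this does not change the Schreier graph. We write $|g|$ for the word length, and $B(r)=\{g:|g|\leq r\}$. For a nonabelian simple group $T$, the least index of a proper subgroup is denoted by $\mu(T)$. It is at least $5$, and tends to infinity with $\#T$.

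We call a primitive group $G$ a {\it Cameron group} if
$$A_a^k\subset G\subset S_a\wr S_k,\qquad a\geq 12,\quad k\geq 1,$$
and $\Omega$ is the set of $k$-tuples of $\ell$-element subsets of $\{1,\dots,a\}$, with $1\leq \ell<a/2$. The bound $a\geq12$ is only a convenience. The image of $G$ in $S_k$ is transitive, and is called the {\it top group}.

We will work with sequences of permutation groups, omitting the index. The words ``bounded'' and ``constant'' and all limits refer to this index. The symbol $o(1)$ denotes a quantity that tends to zero and does not depend on the group element under consideration.

\section{Fixed points and ranks} \label{two}

We use the O'Nan--Scott theorem in the following form, see~\cite{lps} or~\cite[Chapter 4]{dm}.

\begin{prop} \label{ons}
Let $G$ be a primitive group with socle $M$. Then $M$ is transitive. Either $G$ is affine, that is, $M\cong\FF_p^d$ is regular and $G$ acts irreducibly on it, or $M=T_1\times\dots\times T_m$ with all $T_j$ isomorphic to a nonabelian simple group $T$. In the latter case $G\subset\Aut(M)$, the orbits of $G$ on the factors have length at least $m/2$, and one of the following holds:
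\begin{enumerate}
\item $M$ is regular;
\item $\Omega=\Delta^k$ with $k\geq1$, and $G\subset L\wr S_k$ in the product action, where $L\subset\Sym(\Delta)$ is primitive with socle $T^t$, and $m=kt$. If $t\geq 2$, then $L$ is diagonal: $\Delta$ is the set of cosets of the diagonal subgroup of $T^t$, and the elements of $L$ fixing the trivial coset have the form $(\alpha,\dots,\alpha)\pi$ with $\alpha\in\Aut(T)$, $\pi\in S_t$.
\end{enumerate}
\end{prop}

The {\it support} of an element of $\PGL(V)$ is the codimension of the largest eigenspace of any of its lifts, over the algebraic closure. Besides the classification of finite simple groups, we need these known results:

\begin{fact} \label{known}
\
\begin{enumerate}
\item {\rm (Burness--Guralnick~\cite[Corollary 2]{bg})} Let $L$ be an almost simple or diagonal primitive group, other than an alternating or symmetric group acting on subsets. Then $\fpr(g)\leq1/\sqrt3$ for all $g\neq1$.
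\item {\rm (Gluck~\cite{gluck})} Let $T$ be a simple group of Lie type over $\FF_q$. For $g\neq1$ and a nontrivial irreducible character $\chi$, the ratio $|\chi(g)|/\chi(1)$ is bounded by a function of $q$ alone, which tends to zero as $q\to\infty$.
\item {\rm (Larsen--Shalev--Tiep~\cite[Theorem 1.2.1]{lst})} If moreover $T$ is classical and $g$ has support $\nu$ on the natural module, then $|\chi(g)|/\chi(1)\leq q^{-\sqrt\nu/481}$.
\item {\rm (Jordan, see~\cite[Section 3.3]{dm})} Fix $j$. If $a$ is large enough, a primitive subgroup of $S_a$ with a nontrivial element moving at most $j$ points contains $A_a$.
\end{enumerate}
\end{fact}

We will also use the elementary inequality
\begin{equation} \label{centralizer}
\fpr(g)\leq \frac{\# M_x}{[M:C_M(g)]}.
\end{equation}
To see it, we may assume $g$ fixes $x$. For $y\in M$, the point $yx$ is fixed by $g$ exactly when $y^{-1}gyg^{-1}\in M_x$, and the fibers of $y\mapsto y^{-1}gyg^{-1}$ are cosets of $C_M(g)$. For an affine group, (\ref{centralizer}) gives Zariski's bound $\fpr(g)\leq 1/p$ for $g\neq1$; see~\cite{zar}, and~\cite[Proposition 2.2]{ps} for this proof of it.

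\begin{defn} \label{rank}
A {\it rank function} $\rho$ on a sequence of groups $G$ is a function of one of two kinds.
\begin{enumerate}
\item $G$ acts on a set preserving a partition, and the least length of an orbit of $G$ on the parts tends to infinity. Then $\rho(g)$ is the number of parts that $g$ does not fix pointwise.
\item There is a homomorphism $G\to\PGL(V)$ with irreducible image, where $V$ is a vector space over a fixed field $\FF_q$ and $\dim V\to\infty$. Then $\rho(g)$ is the support of the image of $g$.
\end{enumerate}
The elements of rank zero form a normal subgroup, the {\it kernel} of $\rho$. If $G\subset\Sym(\Omega)$, we say $\rho$ {\it controls} $G$ when there is a constant $A\geq1$ such that
$$\fpr(g)\leq A\cdot 2^{-\sqrt{\rho(g)}/A}+o(1)\qquad\mbox{for all } g\in G.$$
\end{defn}

\begin{prop} \label{cases}
Let $G$ be a sequence of primitive groups, none of them a Cameron group, with $n\to\infty$. After passing to a subsequence, one of the following holds:
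\begin{itemize}
\item[(a)] $\fpr(g)=o(1)$ for all $g\neq1$;
\item[(b)] $G$ is controlled by a rank function, and $\fpr(g)=o(1)$ for all $g\neq1$ in its kernel;
\item[(c)] $M=T_1\times\dots\times T_m$ has bounded index in $G$, $\#T\to\infty$, and $M$ is controlled by a rank function with kernel $T_2\times\dots\times T_m$.
\end{itemize}
\end{prop}

\begin{proof}
We pass to subsequences freely, so that each numerical parameter is constant or tends to infinity.

\smallskip
{\it Affine groups.} If $p\to\infty$, Zariski's bound gives (a). If $p$ is constant, the linear part $G\to\GL_d(\FF_p)$ defines a rank function of the second kind, and $\fpr(g)\leq p^{-\rho(g)}$ by (\ref{centralizer}). An element $g\neq1$ with scalar linear part has at most one fixed point. So (b) holds.

\smallskip
{\it Nonabelian socle with $m\to\infty$.} Let $\rho(g)$ be the number of factors $T_j$ that $g$ does not centralize. This is a rank function of the first kind, for the action by conjugation on the disjoint union of the sets $T_j\smallsetminus\{1\}$. Its kernel is trivial. Put $\theta=230/231$. We claim
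\begin{equation}\label{exp}
\fpr(g)\leq\theta^{\rho(g)/8},
\end{equation}
which gives (b).

A cycle of length $e\geq2$ of $g$ on the factors contributes to $[M:C_M(g)]$ a factor at least $(\#T)^{e-1}\geq(\#T)^{e/2}\geq5^e$. A factor $T_j$ that is normalized but not centralized contributes at least $5$. If $M$ is regular, (\ref{centralizer}) thus gives $\fpr(g)\leq5^{-\rho(g)}$.

Suppose next $\Omega=\Delta^k$. We first prove (\ref{exp}) for an element $g\neq1$ of $L$ acting on $\Delta$, where $\rho=\rho(g)$ now counts factors of $T^t$. If $L$ is $A_a$ or $S_a$ acting on subsets, then $a\leq11$ because $G$ is not a Cameron group, so $\#\Delta\leq462$ and $\fpr(g)\leq\theta$. For the other groups $L$ the same bound holds by~\ref{known}(1). This suffices if $\rho\leq8$.

If $\rho>8$, then $L$ is diagonal, and we may assume $g=(\alpha,\dots,\alpha)\pi$. When $\pi$ moves at least $\rho/2$ indices, (\ref{centralizer}) gives
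$$\fpr(g)\leq(\#T)^{1-\rho/4}\leq5^{-\rho/8}.$$
Otherwise $\alpha\neq1$ and $\pi$ fixes more than $\rho/2$ indices. Represent each coset by the tuple whose entry at one chosen fixed index is $1$. In a coset fixed by $g$, the entries at the other fixed indices lie in $C_T(\alpha)$. Hence $\fpr(g)\leq5^{1-\rho/2}\leq5^{-\rho/8}$.

Finally take $g\in L\wr S_k$. Then $\fpr(g)$ is a product, and $\rho(g)$ a sum, over the cycles of $g$ on the $k$ coordinates. We have dealt with cycles of length one. A cycle of length $e\geq2$ contributes $te$ to $\rho(g)$, and at most $(\#\Delta)^{1-e}\leq2^{-te/2}$ to $\fpr(g)$, since $\#\Delta\geq2^t$. This proves (\ref{exp}).

\smallskip
From now on $m$ is constant, so $\#T\to\infty$. All orbits of $T_1$ have the same length, which is at least $\mu(T)$. So the $T_1$-invariants of $\mathbb{C}^\Omega$ have dimension at most $n/\mu(T)$. Their complement is a sum of irreducible $M$-modules with characters $\chi_1\otimes\dots\otimes\chi_m$, where $\chi_1\neq1$. Therefore, for $y=(y_1,\dots,y_m)\in M$,
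\begin{equation}\label{char}
\fpr(y)\leq\frac1{\mu(T)}+\max_{\chi\neq1}\frac{|\chi(y_1)|}{\chi(1)},
\end{equation}
and likewise for the other coordinates. By the classification there are three cases left.

\smallskip
{\it $T$ of Lie type, with $q\to\infty$.} By (\ref{char}) and~\ref{known}(2), $\fpr(y)=o(1)$ for $y\neq1$ in $M$. Let $g\neq1$ be an element of $G$, with fixed set $F$. Since $M$ is transitive, the average of $\#(F\cap yF)/n$ over $y\in M$ is $\fpr(g)^2$. The set $F\cap yF$ is fixed pointwise by $g^{-1}ygy^{-1}\in M$. This commutator is trivial only for $y$ in the proper subgroup $C_M(g)$, whose index is at least $\mu(T)$. Thus $\fpr(g)^2\leq1/\mu(T)+o(1)$, and (a) holds.

\smallskip
{\it $T$ classical, with $q$ constant.} Here $\#\mathrm{Out}(T)$ is bounded, hence so is $[G:M]$. The natural module of $T_1$ defines a rank function of the second kind on $M$; in characteristic two we regard orthogonal groups of odd dimension as symplectic. It controls $M$ by (\ref{char}) and~\ref{known}(3). So (c) holds.

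\smallskip
{\it $T=A_a$, with $a\to\infty$.} Again $[G:M]$ is bounded. Let $\rho(y)$ be the number of points of $\{1,\dots,a\}$ moved by $y_1$. We show $\rho$ controls $M$, which gives (c).

If $M$ is regular or $L$ is diagonal, then $T_1$ acts freely. When $y$ fixes $x$ and $u\in T_1$, it fixes $ux$ only if $u$ commutes with $y_1$. Hence $\fpr(y)\leq1/\mu(T)$ for $y_1\neq1$.

Otherwise $L$ is $A_a$ or $S_a$, and $\fpr(y)$ is at most the fixed point ratio $f(z)$ of $z=y_1$ on $\Delta$. A point stabilizer $H$ of $L$ is transitive on $\{1,\dots,a\}$, because $G$ is not a Cameron group. So either $H$ is primitive and does not contain $A_a$, or $\Delta$ is the set of partitions of $\{1,\dots,a\}$ into $b$ blocks of equal size, with $2\leq b\leq a/2$.

Suppose we have partitions and $b$ is constant. If $6e\leq\rho(y)$, we can choose $u_1,\dots,u_{2e}$ so that the $4e$ points $u_j$, $zu_j$ are distinct. In a partition fixed by $z$, the points $u_{2j-1},u_{2j}$ share a block if and only if $zu_{2j-1},zu_{2j}$ do. For fixed $e$ and a random partition, these $2e$ events become independent as $a\to\infty$, each with probability $1/b$. Thus $f(z)\leq\kappa^e+o(1)$, where $\kappa=b^{-2}+(1-1/b)^2<1$. Taking for $e$ the minimum of $\lfloor\rho(y)/6\rfloor$ and an arbitrarily large constant, we find $f(z)\leq\kappa^{\lfloor\rho(y)/6\rfloor}+o(1)$.

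Suppose instead that $H$ is primitive or $b\to\infty$, and fix $j\geq5$. If $w\neq1$ moves at most $2j$ points, then $f(w)=o(1)$. For primitive $H$ this follows from~\ref{known}(4). In a partition fixed by $w$, a point moved by $w$ shares its block with another such point, so $f(w)\leq2j/b$. Now let $z\neq1$ be arbitrary, with fixed set $F\subset\Delta$. Choose a set of $j$ points that is not $z$-invariant, and let $Q$ be its alternating group. By Cauchy--Schwarz, the average of $\#(F\cap\tau F)/\#\Delta$ over $\tau\in Q$ is at least $f(z)^2$. The commutator $z^{-1}\tau z\tau^{-1}$ fixes $F\cap\tau F$ pointwise, moves at most $2j$ points of $\{1,\dots,a\}$, and is trivial only on a proper subgroup of $Q$. Hence $f(z)^2\leq1/j+o(1)$. As $j$ is arbitrary, $f(z)=o(1)$.
\end{proof}

\section{The separator argument} \label{three}

Alon, Seymour and Thomas~\cite{ast} prove that a graph with $v$ vertices and no $K_h$ minor has a set of at most $h^{3/2}\sqrt v$ vertices whose removal leaves components of at most $2v/3$ vertices. We iterate this theorem as in Lipton and Tarjan~\cite{lt}, and then average along words, in the manner of Coulhon and Saloff-Coste~\cite{cs}.

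\begin{prop} \label{sep}
Let $G\subset\Sym(\Omega)$ be generated by $\Sigma$, and let $r\geq1$ be an integer. Suppose the Schreier graph has no $K_h$ minor after the removal of at most $n/(8r)$ vertices. Then for every list $w_1,\dots,w_N$ of elements of $B(r)$ we have
\begin{equation} \label{thin}
\frac1{N^2}\sum_{i,j}\fpr(w_i^{-1}w_j)\geq\frac1{Cr^2},
\end{equation}
where $C=10^4h^3$.
\end{prop}

\begin{proof}
Put $v_0=48^2h^3r^2$. Remove the given vertices, and then apply the separator theorem to every component with more than $v_0$ vertices, until none is left. When a component with $v$ vertices is cut, charge $h^{3/2}/\sqrt v$ to each of its vertices. The components containing a given vertex shrink by a factor at least $3/2$ at each step, so its total charge is at most
$$\frac{h^{3/2}}{\sqrt{v_0}}\sum_{j\geq0}(2/3)^{j/2}\leq\frac{6h^{3/2}}{\sqrt{v_0}}=\frac1{8r}.$$
Altogether we have removed a set $Z$ of at most $n/(4r)$ vertices, and the remaining components have at most $v_0$ vertices.

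Write $w_i=s_r\cdots s_1$ with $s_j\in\Sigma$. For a random $x\in\Omega$, each of the points $x,s_1x,\dots,w_ix$ is uniformly distributed. With probability at least $1-(r+1)/(4r)\geq1/2$ none of them is in $Z$, and then $w_ix$ lies in the component of $x$. Let $p_x$ be the proportion of indices $i$ for which $w_ix$ lies in the component of $x$, with $p_x=0$ on $Z$. The average of $p_x$ is at least $1/2$. By Cauchy--Schwarz, the proportion of pairs $(i,j)$ with $w_ix=w_jx$ is at least $p_x^2/v_0$. Averaging over $x$, the left hand side of (\ref{thin}) is at least $1/(4v_0)$.
\end{proof}

We say a sequence of permutation groups with generating sets is {\it thin} if there is an integer $C$ such that, for each $r$, inequality (\ref{thin}) holds for all lists in $B(r)$ from some term of the sequence on. A sequence of subgroups $M$ of index at most a constant $b$ in a thin sequence is again thin: by Schreier's lemma $M$ is generated by $M\cap B(2b-1)$, and we need only multiply $C$ by $(2b-1)^2$.

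\begin{corollary} \label{growth}
Let $G$ be a thin sequence with normal subgroups $K$. Suppose that, for each $r$, we have $\fpr(g)=o(1)$ for $g\in B(r)\smallsetminus K$. Then $G/K$ has a nilpotent subgroup of bounded index.
\end{corollary}

\begin{proof}
Fix $r$. If $B(r)$ contained $N=2Cr^2$ elements distinct modulo $K$, the left hand side of (\ref{thin}) would be at most $1/N+o(1)$. So, from some term on, the ball of radius $r$ in $G/K$ has fewer than $2Cr^2$ elements. Now apply the finitary form of Gromov's theorem~\cite[Section 8]{gromov}: given $C'$ and $d$, there are $R$ and $c$ such that a group whose balls of radius $r=1,\dots,R$ have at most $C'r^d$ elements has a nilpotent subgroup of index at most $c$.
\end{proof}

\section{Independent conjugates} \label{four}

We need a version of P.~M.~Neumann's separation lemma~\cite{neumann} with a polynomial bound on word length.

\begin{lemma} \label{escape}
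Let a group generated by $\Sigma$ act linearly on $V$, and let $D\geq2$ be an integer. Let $v_1,\dots,v_N$ be nonzero vectors, and let $W$ be a subspace of dimension less than $D$. Suppose $V$ has no nonzero invariant subspace of dimension less than $D^{2^N}$. Then there is an element $g$ with $|g|\leq ND^{2^N}$ and $gv_j\notin W$ for all $j$.

The same holds for an action on a set, with points, subsets and cardinality in place of nonzero vectors, subspaces and dimension.
\end{lemma}

\begin{proof}
We use induction on $N$, the case $N=0$ being trivial. Start with $E=\{1\}$, and put $W_E=\bigcap_{e\in E}e^{-1}W$. If $W_E\neq0$, it is not invariant. So there are $s\in\Sigma$ and $e\in E$ with $W_E\not\subset(es)^{-1}W$, and adding $es$ to $E$ lowers the dimension of $W_E$. We end with a set $E$ of at most $D$ elements, of length at most $D$, such that $W_E=0$.

The space $W'=\sum_{e\in E}e^{-1}W$ has dimension less than $D^2$. By induction there is $g'$ with $|g'|\leq(N-1)D^{2^N}$ and $g'v_j\notin W'$ for $j<N$. Since $W_E=0$, there is $e\in E$ with $eg'v_N\notin W$. Then $g=eg'$ has the required properties. For sets, replace $0$ by the empty set and sums by unions.
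\end{proof}

\begin{prop} \label{cube}
Let $G$ be a sequence of groups with generating sets and a rank function $\rho$. Suppose each term contains an element $\sigma$ of bounded length and constant rank $b>0$. Then there is a polynomial $P$ with the following property. For each $s\geq1$, from some term of the sequence on, there are elements $w_I\in B(P(s))$, indexed by the subsets $I$ of $\{1,\dots,s\}$, such that
$$\rho(w_I^{-1}w_J)\geq\#(I\bigtriangleup J).$$
\end{prop}

\begin{proof}
We will choose conjugates $\sigma_j=g_j\sigma g_j^{-1}$, for $1\leq j\leq s$, with $|g_j|$ bounded by a polynomial in $s$. We then let $w_I$ be the product of the $\sigma_j$ with $j\in I$, in increasing order.

Suppose $\rho$ is of the first kind, and let $U$ be the set of the $b$ parts not fixed pointwise by $\sigma$. By Lemma~\ref{escape}, with $N=b$ and $D=bs+1$, we can choose $g_1,\dots,g_s$ successively so that the sets $g_jU$ are disjoint. The $\sigma_j$ then act on disjoint sets, and $\rho(w_I^{-1}w_J)=b\cdot\#(I\bigtriangleup J)$.

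Suppose $\rho$ is of the second kind. We may assume $\dim V>2bs$. The largest eigenspace of a lift of $\sigma$ has dimension greater than $\frac12\dim V$, so its eigenvalue is Galois invariant and lies in $\FF_q$. Hence $\sigma$ has a lift $1+u\in\GL(V)$ with $u$ of rank $b$. Let $U\subset V$ be the image of $u$, and $U'\subset V^*$ the image of its transpose.

Lift the generators to $\GL(V)$, and let the group they generate act on $V\oplus V^*$. Both summands are irreducible, so a nonzero invariant subspace has dimension at least $\dim V$. Apply Lemma~\ref{escape}, with $D=2bs$, to the fewer than $2q^b$ nonzero vectors of $U$ and of $U'$. We obtain successively $g_1,\dots,g_s$ such that the spaces $U_j=g_jU$ are linearly independent, and so are the spaces $g_jU'$. Write $1+u_j$ for the corresponding lift of $\sigma_j$, and $\hat w_I$ for the resulting lift of $w_I$.

The two independence conditions say that the sum map $\alpha:\bigoplus U_j\to V$ is injective, and that
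$$\beta:V\to\bigoplus U_j,\qquad \beta(v)=(u_1v,\dots,u_sv),$$
is surjective. Now $\hat w_I-1$ is the sum of the products $u_{j_1}\cdots u_{j_e}$ over all nonempty sequences $j_1<\dots<j_e$ in $I$. Therefore $\hat w_I-1=\alpha X_I\beta$, where $X_I$ is a block upper triangular endomorphism of $\bigoplus U_j$. Its $j$-th diagonal block is the identity if $j\in I$, and zero otherwise. The rank of $\hat w_I^{-1}\hat w_J-1$ equals that of $X_J-X_I$, so it lies between $b\cdot\#(I\bigtriangleup J)$ and $bs$. As $\dim V>2bs$, this rank is $\rho(w_I^{-1}w_J)$.
\end{proof}

\begin{corollary} \label{free}
Let $G$ be a thin sequence controlled by a rank function with kernel $K$. Then, for each $r$, we have $\fpr(g)=o(1)$ for $g\in B(r)\smallsetminus K$. In particular, $G/K$ has a nilpotent subgroup of bounded index.
\end{corollary}

\begin{proof}
Otherwise, along a subsequence there are elements $\sigma\in B(r)\smallsetminus K$ with $\fpr(\sigma)$ bounded away from zero. Their rank is positive and bounded, and we may assume it is constant. Fix $s$, and apply (\ref{thin}) to the $2^s$ elements $w_I$ of Proposition~\ref{cube}. By Hoeffding's inequality, the proportion of pairs with $\#(I\bigtriangleup J)<s/4$ is at most $e^{-s/8}$. Passing to the limit along the sequence, we find
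$$\frac1{C\,P(s)^2}\leq e^{-s/8}+A\cdot2^{-\sqrt s/(2A)}.$$
This is false for large $s$. The last statement follows from Corollary~\ref{growth}.
\end{proof}

\section{Conclusion} \label{five}

\begin{thm} \label{primitive}
For every $h$ there are $c$ and $\varepsilon>0$ with the following property. Let $G$ be a primitive group of degree $n$. Suppose some Schreier graph of $G$ has no $K_h$ minor after the removal of at most $\varepsilon n$ vertices. Then either
\begin{enumerate}
\item $G$ has an abelian normal subgroup of index at most $c$, or
\item $G$ is a Cameron group, and its top group has a nilpotent subgroup of index at most $c$.
\end{enumerate}
\end{thm}

\begin{proof}
If not, choose for each $i$ a counterexample with $c=i$ and $\varepsilon=1/i$. This sequence is thin by Proposition~\ref{sep}, and $n\to\infty$ because (1) fails.

Suppose infinitely many terms are Cameron groups, and keep only those. Since (2) fails, $k\to\infty$. The number $\rho(g)$ of indices in $\{1,\dots,k\}$ moved by $g$ is a rank function of the first kind. The coordinates of a fixed point along a cycle are determined by one of them, so $\fpr(g)\leq2^{-\rho(g)/2}$. By Corollary~\ref{free} the top group has a nilpotent subgroup of bounded index, a contradiction.

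We may therefore apply Proposition~\ref{cases}. In case (c) the sequence $M$ is thin, and by Corollary~\ref{free} the group $T_1$ has a nilpotent subgroup of bounded index. This is impossible for nonabelian simple groups of unbounded order.

In case (a), and in case (b) by Corollary~\ref{free}, the hypothesis of Corollary~\ref{growth} holds with $K=1$. So $G$ has a nilpotent subgroup $N$ of bounded index, which we may take to be normal. If $N\neq1$, its center is a nontrivial normal subgroup of $G$, hence is transitive. A transitive abelian group is its own centralizer, so $N$ is abelian. This contradicts the failure of (1).
\end{proof}

The next proof adapts to graphs the reduction to indecomposable coverings in~\cite{gut}.

\begin{thm} \label{factors}
For every $h$ there is $c$ such that, if a finite permutation group has a Schreier graph with no $K_h$ minor, then each of its composition factors is cyclic, alternating, or of order at most $c$.
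\end{thm}

\begin{proof}
For primitive groups this follows from Theorem~\ref{primitive}. Recall that a composition factor of a subdirect product is a composition factor of one of the factors. We may thus assume $G$ is transitive. Choose a chain of $G$-sets
$$\Omega=\Omega_0\to\Omega_1\to\dots\to\Omega_l=\{\mathrm{pt}\}$$
that cannot be refined. For $y\in\Omega_{j+1}$, the stabilizer $G_y$ induces a primitive group $H_j$ on the fiber $\Phi\subset\Omega_j$ over $y$. The kernel of the action on $\Omega_{j+1}$ induces on $\Omega_j$ a subdirect product of copies of a normal subgroup of $H_j$. So every composition factor of $G$ is a composition factor of some $H_j$.

By Mader's theorem~\cite{mader} there is $h'$, depending only on $h$, such that every graph of minimum degree at least $h'-1$ has a $K_h$ minor. It is enough to show $H_j$ has a Schreier graph with no $K_{h'}$ minor.

We first show the Schreier graph on $\Omega_j$ has none. Otherwise it contains $h'$ disjoint trees, any two of which are joined by an edge. Choose a generator for each edge involved. This generator defines a perfect matching between the fibers in $\Omega$ over the two ends of the edge. Each tree then lifts to a disjoint union of trees. Contracting the lifted trees, we find a minor of the Schreier graph on $\Omega$ that is regular of degree $h'-1$. This contradicts the choice of $h'$.

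Now take a spanning tree of the Schreier graph on $\Omega_{j+1}$, with a generator chosen for each edge. For $z\in\Omega_{j+1}$, let $\tau_z\in G$ be the word read along the tree from $y$ to $z$. By Schreier's lemma, $G_y$ is generated by the elements $\tau_{sz}^{-1}s\tau_z$ with $s\in\Sigma$. The sets $\{\tau_zx:z\in\Omega_{j+1}\}$, for $x\in\Phi$, are connected and partition $\Omega_j$. Contracting them gives the Schreier graph of $H_j$ for these generators. Being a minor of the graph on $\Omega_j$, it has no $K_{h'}$ minor.
\end{proof}

A graph drawn on a surface of genus $g$ has no $K_h$ minor once $h$ is large in terms of $g$. So Theorem~\ref{factors} contains the Guralnick--Thompson conjecture.

\begin{prop} \label{rigid}
For every $h$ there is $n_0$ with the following property. Let $G\subset\Sym(\Omega)$ be primitive of degree $n>n_0$, with a Schreier graph that has no $K_h$ minor. Then every $G$-set $\Omega'$ with the same permutation character as $\Omega$ is isomorphic to $\Omega$.
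\end{prop}

\begin{proof}
Take $c$ as in Theorem~\ref{primitive}, and put $n_0=c^c$. The character determines the number of orbits of every subgroup, so both $G$ and its socle $M$ are transitive on $\Omega'$. Fix $x\in\Omega$ and $y\in\Omega'$. The groups $G_x$ and $G_y$ have the same order, and we must show they are conjugate.

In case (1) of the theorem, $G$ is affine, $n=p^d$ and $\#G_x\leq c$. The irreducible module $M$ is spanned by an orbit of $G_x$, so $d\leq c$ and $p>c$. Thus $G_x$ and $G_y$ are complements to the normal Sylow subgroup $M$, and they are conjugate by the Schur--Zassenhaus theorem.

In case (2), we may assume $M_x=H^k\subset M=A_a^k$, where $H$ is the stabilizer of a set of $\ell$ points. The groups $M_x$ and $M_y$ meet each conjugacy class of $M$ in the same number of elements. Hence $H_j=M_y\cap T_j$ meets each class of $A_a$ in as many elements as $H$ does. Comparing orders, $M_y=H_1\times\dots\times H_k$. By Burnside's lemma $H_j$ has two orbits on $\{1,\dots,a\}$, say of lengths $b$ and $a-b$.

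We claim $\ell\in\{b,a-b\}$. If $a$ is even, $H$ contains an element with just two cycles, of lengths $\ell$ and $a-\ell$. So does $H_j$, and the claim follows. If $a$ is odd, $H$ and $H_j$ contain elements with just three cycles, of lengths $\ell$, $e$, $a-\ell-e$, for every $0<e<a-\ell$. One of the two orbits of $H_j$ is one of these cycles. There are at least six values of $e$, and for at most four of them $e$ or $a-\ell-e$ belongs to $\{b,a-b\}$. Any other value proves the claim.

Since $\#H_j=\#H$, each $H_j$ is the full stabilizer of a set of $\ell$ points. Thus $M_y=M_{x'}$ for some $x'\in\Omega$. The group $M_{x'}$ is nontrivial and fixes a point, so it is not normal in $G$. Its normalizer is therefore the maximal subgroup $G_{x'}$. This normalizer contains $G_y$, and so $G_y=G_{x'}$.
\end{proof}

We finally turn to drums, as in~\cite{os,st}. Fix a polygon with sides numbered $1,\dots,r$. A {\it drum} is a connected plane domain made of $n$ nonoverlapping copies of the polygon, glued along some of their sides, in such a way that two copies glued along a side are mirror images in that side. The involution $\theta_j$ exchanges tiles glued along the $j$-th side and fixes the other tiles. The operator group is $\langle\theta_1,\dots,\theta_r\rangle$. A second drum with the same tile and with involutions $\theta'_j$ is transplantable to the first if there is an invertible matrix $X$ such that $X\theta_j=\theta'_jX$ for all $j$, the involutions being regarded as permutation matrices.

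\begin{thm} \label{drums}
There is an absolute constant $n_0$ such that two transplantable plane drums with more than $n_0$ tiles are congruent, provided the operator group of one of them is primitive. In particular, for each $r$ only finitely many pairs of gluing patterns with primitive operator group yield noncongruent transplantable drums, and only finitely many primes occur as the number of tiles of a noncongruent transplantable pair.
\end{thm}

\begin{proof}
Let $\Omega$ and $\Omega'$ be the two sets of tiles, and suppose $G=\langle\theta_1,\dots,\theta_r\rangle$ is primitive on $\Omega$. Join an interior point of each tile, by disjoint arcs, to the midpoints of its glued sides. This draws the Schreier graph in the plane, so it has no $K_5$ minor.

Conjugation by $X$ shows that $\theta_j\mapsto\theta'_j$ extends to an action of $G$ on $\Omega'$ with the same character as $\Omega$. Let $n_0$ be given by Proposition~\ref{rigid} for $h=5$. If $n>n_0$, there is a bijection $\Omega\to\Omega'$ carrying each $\theta_j$ to $\theta'_j$. The two drums are then unfolded from one tile by the same reflections, and so they are congruent. The last statement holds because a transitive group of prime degree is primitive.
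\end{proof}

\end{document}
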